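\documentclass{amsart}
\usepackage{amssymb}
\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathcal C}
\newcommand{\A}{\mathcal A}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\ph}{\varphi}
\newcommand{\ttt}{\otimes}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\del}{\partial}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\vr}{vr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\FPdim}{FPdim}

\begin{document}

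\title{On modular categories and the Thurston norm}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}\label{s:intro}

This paper concerns the sharpness of the simplest estimate that a
three-dimensional topological quantum field theory gives for the
genus of surfaces in a 3-manifold. Such a theory assigns a vector space
$V(\Sigma)$ to a closed surface and an operator $Z(W)$ to a cobordism.
If a surface $S$ separates the two ends of $W$, then $Z(W)$ factors
through $V(S)$, so
\begin{equation}\label{e:basic}
\rk Z(W)\le \dim V(S).
\end{equation}
In the Reshetikhin--Turaev theory of a modular category $\CC$, the
right-hand side grows as $\Delta^{-\chi(S)}$, where
$\Delta=\sqrt{\FPdim\CC}$. Thus the rank of $Z(W)$ bounds the Thurston
norm from below. The idea goes back to Turaev and Viro (see
\cite{Gi}). In physical language \eqref{e:basic} is a bound on
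entanglement, and in \cite{BDF} it was compared with the
Ryu--Takayanagi formula.

It is natural to ask whether this estimate determines the Thurston
norm. For a fixed $\CC$, applied to $W$ alone, it does not
(Example~\ref{x:twist}). The genus bound given by the Alexander
polynomial has the same defect, but Friedl and Vidussi \cite{FV1}
showed that it becomes sharp after twisting by finite covers; see
\cite{FK, Her} for versions for sutured manifolds. These are theorems
about homology, which governs the field theories of pointed
categories. As far as we know, the question has remained open for
theories such as Chern--Simons theory for $SU(2)$ at a general level,
where the rank has no homological description.

Our aim is to answer it for every non-trivial modular category. We
prove the following.

\begin{enumerate}
\item Let $W$ be a connected irreducible cobordism with non-empty
  boundary, and let $x(W)$ be the least complexity $\chi_-(S)$ of a
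  surface separating its two ends. Then
  $$
  \limsup_{\wt W}\ \frac{\log\rk Z(\wt W)}{\deg(\wt W/W)}
  =x(W)\log\Delta,
  $$
  where $\wt W$ runs over the directed set of connected finite covers
  of $W$ (Theorem~\ref{t:main}). Unitarity of $\CC$ is not assumed.

\item As a consequence, any one non-trivial modular category, for
  instance the Fibonacci category, computes the Thurston norm of every
  closed irreducible 3-manifold (Corollary~\ref{c:norm}).

\item If $\CC$ is not pointed, the covers can be replaced by
  permutation orbifolds of the theory, evaluated on $W$ itself
  (Theorem~\ref{t:orbifold}). In particular, the inequalities
  \eqref{e:basic} for these orbifolds determine the genus of a knot
  (Corollary~\ref{c:knots}).

\item For any one prime $p\ge5$, the $SO(3)$ invariants of finite
  covers at a $p$-th root of unity decide whether a cohomology class
  is fibered (Theorem~\ref{t:fibered}).
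\end{enumerate}

As in \cite{FV1}, we begin with Agol's theorem \cite{Ag}, which places
a given class in the closure of a fibered cone of a finite cover. For
Alexander polynomials one then uses the Newton polytope to pass from
the cone to its boundary. Our substitute for this step is to write the
operators of cyclic covers as traces of products of operator-valued
matrices. A neighboring fibered class changes only one factor of the
product, and we show that the ranks of the original traces grow at
least as fast as those of the changed ones.

Here is the plan of the paper. Sections~\ref{s:cuts} and~\ref{s:tqft}
collect what we need about 3-manifolds and field theories, and give
the upper bound in (1). The new ingredient is contained in
Sections~\ref{s:products} and~\ref{s:cyclic}. In Section~\ref{s:rank}
we deduce the main theorem. Sections~\ref{s:orbifolds}
and~\ref{s:fibered} are devoted to orbifolds and to fibered classes.

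All manifolds are smooth and oriented and, except for infinite covers,
compact. All vector spaces are complex. A cover need not be connected
unless we say so.

\section{Cobordisms and cuts}\label{s:cuts}

This section contains the topological preliminaries. The two theorems
in it are quoted from the literature, and the lemmas are standard.

A {\em cobordism} is a 3-manifold $W$ whose boundary components are
divided into incoming ones, $\del_-W$, and outgoing ones, $\del_+W$.
Either part may be empty. We orient them so that they are homologous
in $W$. For a closed surface $S$, let $\chi_-(S)$ be the sum of $-\chi$
over its components other than spheres. The {\em Thurston norm}
$\|z\|$ of a class $z\in H_2(Y;\Z)$ is the least value of $\chi_-$ on a
closed embedded surface representing $z$; it is a seminorm \cite{Th}.
For closed $Y$ we identify $H_2(Y)$ with $H^1(Y)$.

\begin{definition}\label{d:cut}
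A {\em cut} of a cobordism $W$ is a closed surface $S$ in its interior
which decomposes $W$ into a cobordism from $\del_-W$ to $S$ and a
cobordism from $S$ to $\del_+W$. We denote by $x(W)$ the least value
of $\chi_-$ on a cut.
\end{definition}

\begin{lemma}\label{l:cut}
One has $x(W)=\|[\del_+W]\|$.
\end{lemma}
\begin{proof}
Every cut is homologous to $\del_+W$. Conversely, let $S$ be a surface
in the interior homologous to $\del_+W$. A 3-chain bounded by
$\del_+W-S$ gives a locally constant integer function $h$ on
$W\setminus S$ which is $0$ near $\del_-W$, is $1$ near $\del_+W$, and
jumps by $1$ across $S$. The frontier of $\{h\ge1\}$ is a cut, and it
is a union of components of $S$.
\end{proof}

\begin{theorem}[{\cite[Corollary 6.18]{G1}}]\label{t:gabai}
Let $Y$ be a 3-manifold, $z\in H_2(Y;\Z)$, and $n\ge1$. If a continuous
map $T\to Y$ of a closed surface represents $nz$, then
$\chi_-(T)\ge n\|z\|$.
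\end{theorem}

In particular, $x(\wt W)=n\,x(W)$ for a cover $\wt W\to W$ of degree
$n$.

Let $M$ be closed, and let $S\subset M$ be a closed surface dual to
$\ph\in H^1(M;\Z)$. We denote by $X(M,S)$ the cobordism from $S$ to $S$
obtained by cutting $M$ along $S$. Write $S=f^{-1}(0)$, where $0$ is a
regular value of a map $f\colon M\to\R/\Z$ representing $\ph$, and let
$\wt f\colon M_\infty\to\R$ be the lift of $f$ to the $\Z$-cover defined
by $\ph$. Then the $m$-fold composition $X(M,S)^m$ is
$\wt f^{-1}[0,m]$. If $g$ is another map representing $\ph$, then
$\wt f-\wt g$ is bounded.

\begin{lemma}\label{l:powers}
Let $M$ be closed and connected, let $S$ be a connected non-separating
surface dual to $\ph$, and put $X=X(M,S)$.
\begin{enumerate}
\item Every surface dual to $\ph$ lifts to a cut of $X^m$ for all
  large $m$.
\item $x(X^m)=\|\ph\|$ for all large $m$.
\item If $M$ is irreducible, then so is $X^m$.
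\end{enumerate}
\end{lemma}
\begin{proof}
If $T=g^{-1}(0)$, then $\wt g^{-1}(\lfloor m/2\rfloor)$ is a cut of
$X^m$ for large $m$. This gives (1) and one inequality in (2). The
other follows from Theorem~\ref{t:gabai}, applied to the projection of
a cut to $M$. Covers of irreducible manifolds are irreducible
\cite{MSY}, so a sphere in $X^m$ bounds a ball in the $m$-fold cyclic
cover of $M$. This ball cannot contain a non-separating surface, so it
lies in $X^m$.
\end{proof}

A class in $H^1(M;\Z)$ is {\em fibered} if it is represented by a
fibration $M\to\R/\Z$ or, equivalently, by a nowhere vanishing closed
1-form. The fiber need not be connected.

\begin{theorem}[\cite{Ag, PW2}]\label{t:agol}
Let $M$ be a closed connected irreducible 3-manifold whose JSJ
decomposition has at least one torus and at least one hyperbolic
piece, and let $\ph\in H^1(M;\Z)$. Then there exist a connected finite
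cover $\pi\colon M'\to M$ and a primitive class $\psi\in H^1(M';\Z)$
such that $N\pi^*\ph+\psi$ is fibered for all integers $N\ge0$.
\end{theorem}

Indeed, $\pi_1M$ is virtually special by \cite{PW2}, hence virtually
RFRS. By \cite[Theorem 5.1]{Ag}, in some finite cover the pull-back of
$\ph$ lies in the closure of the open cone over a fibered face of the
norm ball. (For $\ph=0$ this says that $M$ virtually fibers.) One takes
for $\psi$ any primitive class in that open cone.

To apply this theorem to a cobordism we have to close the cobordism
up. The use of a null-homotopic knot for such a purpose is borrowed
from \cite{BW}.

\begin{lemma}\label{l:closing}
Let $W$ be a connected irreducible cobordism, other than a ball, with
non-empty incompressible boundary. Then there is a cobordism $W'$ from
$\del_+W$ to $\del_-W$ such that the closed manifold $M=W\cup W'$
satisfies the assumptions of Theorem~\ref{t:agol} and retracts
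onto $W$.
\end{lemma}
\begin{proof}
Let $\overline W$ be the mirror image of $W$. It has no boundary
spheres, so by \cite{My} it contains a null-homotopic knot $K$ whose
exterior is irreducible and has incompressible boundary. Form $W'$ by
removing a tubular neighborhood of $K$ from $\overline W$ and gluing in
the exterior $E$ of the figure-eight knot. Then $M$ is a union of
irreducible manifolds along incompressible surfaces. So it is
irreducible, and $E$ is a hyperbolic piece of its JSJ decomposition.
The folding map $W\cup\overline W\to W$ is null-homotopic on $\del E$,
because $K$ is null-homotopic. Hence its restriction to the complement
of the neighborhood of $K$ extends over $E$.
\end{proof}

\section{Reshetikhin--Turaev theory}\label{s:tqft}

From here on $\CC$ is a semisimple modular category over $\C$ with
$r\ge2$ isomorphism classes of simple objects, and
$\Delta=\sqrt{\FPdim\CC}>1$. We have $r\le\Delta^2$, with equality
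exactly when $\CC$ is pointed. We recall the properties of the
associated field theory $(V,Z)$ that will be used; see
\cite{Tu, BK}.

The theory is defined on closed surfaces with colored marked points and
on cobordisms containing colored ribbon graphs. It takes disjoint
unions to tensor products. It takes gluing along boundary components
to contraction of tensors, up to a power of the anomaly, which is a
root of unity \cite[Theorem 3.1.19]{BK}. In particular the number
$$
\rk W=\rk Z(W)
$$
is well defined and is multiplicative under disjoint union. Replacing
$\CC$ by a Deligne power $\CC^{\boxtimes k}$ raises $r$, $\Delta$ and
all ranks to the power $k$, and for a suitable $k$ it removes the
anomaly. Until Section~\ref{s:fibered} we therefore assume, with no
loss, that there is no anomaly.

\begin{lemma}\label{l:verlinde}
If a closed surface $S$ has $b$ components of positive genus, then
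$$
\Delta^{\chi_-(S)}\le\dim V(S)\le r^b\Delta^{\chi_-(S)}.
$$
\end{lemma}
\begin{proof}
The space of a sphere is one-dimensional. For genus $g\ge1$ the
Verlinde formula gives the dimension $\sum_\xi f_\xi^{\,g-1}$. Here $\xi$
runs over the $r$ characters of the fusion ring, and
$f_\xi=\sum_L|\xi(L)|^2$, the sum being over simple objects. Since
$|\xi(L)|\le\FPdim L$, we have $f_\xi\le\Delta^2$, with equality for
$\xi=\FPdim$.
\end{proof}

Let $\Gamma$ be a union of disjoint oriented circles in a surface
$\Sigma$. Attach 2-handles to $\Sigma\times[0,1]$ along
$\Gamma\times1$, and frame their cocores. We get a cobordism from
$\Sigma$ to the surgered surface $\wh\Sigma$, on which the ends of the
cocores are marked points. A coloring $a$ of the circles by simple
objects colors the cocores. Denote the colored cobordism by $U_a$ and
its reverse by $\overline U_a$. The {\em factorization property}
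(\cite[Chapter V]{Tu}, \cite[Chapter 5]{BK}; cf.\ \cite{BHMV}) says
that both maps
\begin{equation}\label{e:factor}
V(\Sigma)\xrightarrow{\ (Z(U_a))_a\ }\bigoplus_aV(\wh\Sigma,a)
\xrightarrow{\ \sum_aZ(\overline U_a)\ }V(\Sigma)
\end{equation}
are isomorphisms.

\begin{lemma}\label{l:handles}
Let $W$ be obtained from $W_1$ by attaching 1-handles, each with both
feet in $\del_-W_1$ or both feet in $\del_+W_1$. Then
$\rk W=\rk W_1$.
\end{lemma}
\begin{proof}
Apply \eqref{e:factor} to the belt circles of the handles, and take
the summand in which all colors are the unit object. We see that
$Z(W)$ is $Z(W_1)$ preceded by a surjection and followed by an
injection.
\end{proof}

The next lemma is a form of the argument of Turaev and Viro explained
in \cite{Gi}.

\begin{lemma}\label{l:fiber}
Let $M$ be closed, let $g\colon M\to\R/\Z$ be a fibration with fiber
$\Phi$, and let $T$ be any surface homologous to $\Phi$. Then
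$\rk X(M,T)\ge\Delta^{\chi_-(\Phi)}$.
\end{lemma}
\begin{proof}
Write $T=f^{-1}(0)$ as above. For large $t$, the product cobordism
$\wt g^{-1}[-t,t]$ is the composition of its three parts
$\{\wt f\le0\}$, $\wt f^{-1}[0,1]$ and $\{\wt f\ge1\}$. Hence an
automorphism of $V(\Phi)$ factors through the operator of $X(M,T)$.
Now use Lemma~\ref{l:verlinde}.
\end{proof}

\begin{definition}\label{d:vr}
For a finite cover $\wt W$ of a connected cobordism $W$, let
$$
\rho(\wt W/W)=\frac{\log\rk\wt W}{\deg(\wt W/W)\,\log\Delta},
$$
with $\log0=-\infty$. The {\em virtual rank} of $W$ is
$$
\vr(W)=\inf_{W_0\to W}\ \sup_{\wt W\to W_0}\rho(\wt W/W),
$$
where both arrows run over connected finite covers.
\end{definition}

This is the upper limit of Section~\ref{s:intro}, divided by
$\log\Delta$. For a disconnected cover, $\rho$ is a weighted average of
its values on the components. So the supremum is the same if
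disconnected covers $\wt W$ are allowed.

\begin{proposition}\label{p:upper}
For every connected cobordism $W$ one has $\vr(W)\le x(W)$.
\end{proposition}
\begin{proof}
Among the cuts with $\chi_-=x(W)$, choose a cut $S$ of least total
genus. Compressing a cut gives a cut. A compression does not increase
$\chi_-$, and it lowers either $\chi_-$ or the total genus. So $S$ is
incompressible, and by the loop theorem its components are
$\pi_1$-injective. Let $S_1,\dots,S_b$ be those of positive genus.

The group $\pi_1W$ is residually finite, by \cite{He2} and
geometrization. Given $K$, we can therefore find a finite quotient of
it in which each $\pi_1S_j$ has image of order at least $K$. Let $W_0$
be the corresponding regular cover, and let $\wt W\to W_0$ be a cover
of degree $n$ over $W$. The preimage of $S$ in $\wt W$ is a cut with
$\chi_-=n\,x(W)$, and it has at most $nb/K$ components of positive
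genus. By \eqref{e:basic} and Lemma~\ref{l:verlinde},
$$
\rho(\wt W/W)\le x(W)+\frac{b\log r}{K\log\Delta}.
$$
It remains to let $K\to\infty$.
\end{proof}

\begin{example}\label{x:twist}
Covers cannot be dispensed with. Let $K_j$ be the twist knot which
bounds the plumbing of a Hopf band and a band with $j$ full twists.
Then $K_0$ is trivial and the other $K_j$ have genus one. Let $\ell$ be
the order of the twist of $\CC$. One passes from $K_0$ to $K_\ell$ by
regluing a solid torus, disjoint from the Seifert surface, with the
$\ell$-th power of a Dehn twist. This power acts trivially on the space
of the torus.

Now take the connected sum of $g\ge1$ copies of $K_\ell$, and let $X$
be its zero surgery cut along the capped Seifert surface. Then
$\rk X^m$ is the same as for a genus $g$ Seifert surface of the trivial
knot, so $\rk X^m\le1$ for large $m$ by Lemma~\ref{l:powers}(1). On the
other hand, $x(X^m)=2g-2$ by \cite{G2}.
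\end{example}

\section{Cyclic products}\label{s:products}

This section is pure linear algebra. The operators considered here are
known as matrix product operators, and the reduction to block
triangular form used below is familiar from the theory of matrix
product states \cite{PVWC}. Our concern is what this reduction does to
ranks. For the relation between ranks and cuts in general tensor
networks, see \cite{CFW, CFS}.

Let $B,H,H'$ be finite-dimensional vector spaces, $d=\dim B$, and let
$$
A\in\End(B)\ttt\Hom(H,H').
$$
After choosing a basis of $B$ we regard $A$ as a $d\times d$ matrix with
entries in $\Hom(H,H')$. Define a matrix $A^{(n)}$ with entries in
$\Hom(H^{\ttt n},H'^{\ttt n})$, and its trace $P_n$, by
$$
A^{(n)}_{ij}=\sum_{i_1,\dots,i_{n-1}}
A_{ii_1}\ttt A_{i_1i_2}\ttt\dots\ttt A_{i_{n-1}j},
\qquad
P_n=\sum_iA^{(n)}_{ii}.
$$
Let $o_n$ be the largest rank of a linear combination of the entries of
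$A^{(n)}$. Neither $P_n$ nor $o_n$ depends on the basis.

\begin{theorem}\label{t:product}
Suppose that $o_n\ge c\mu^n$ for some $c,\mu>0$ and all $n\ge1$. Then
for every $n\ge1$ there is an $N$ such that $n\le N<n+d^2$ and
$$
\rk P_N\ge\mu^n/d^3.
$$
\end{theorem}

We split the proof into two lemmas. Let $e_\alpha$ be the matrix units
of $\Hom(H,H')$ in some bases of $H$ and $H'$, and write
$A=\sum a_\alpha\ttt e_\alpha$. For a word $w=\alpha_1\dots\alpha_n$ put
$a_w=a_{\alpha_1}\cdots a_{\alpha_n}$ and
$e_w=e_{\alpha_1}\ttt\dots\ttt e_{\alpha_n}$. Then
$$
A^{(n)}=\sum_{|w|=n}a_w\ttt e_w,\qquad
P_n=\sum_{|w|=n}\tr(a_w)\,e_w.
$$
Let $\A\subset\End(B)$ be the unital algebra generated by the
$a_\alpha$. Choose the basis of $B$ adapted to a composition series of
$B$ as an $\A$-module. Then $A$ is block upper triangular, with
diagonal blocks $A_1,\dots,A_s$. Let $q_n$ be the largest rank of an
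entry of one of the matrices $A_t^{(n)}$, and put $q_0=1$.

\begin{lemma}\label{l:diagonal}
Under the assumption of Theorem~\ref{t:product}, $q_m\ge\mu^m/d$ for
all $m\ge1$.
\end{lemma}
\begin{proof}
Rank is subadditive, and it is multiplicative under tensor product.
Hence $q_{m+n}\le d\,q_mq_n$. Suppose that $dq_m<\mu^m$ for some $m$,
and choose $0<\nu<\mu$ with $dq_m\le\nu^m$. Dividing $n$ by $m$ with
remainder, we get $q_n\le C\nu^n$ for all $n\ge0$, where $C$ does not
depend on $n$.

In a non-zero term of $A^{(n)}_{ij}$, the sequence
$i,i_1,\dots,i_{n-1},j$ moves monotonically through the blocks, so it
changes block at most $d-1$ times. Group the terms according to the
positions of these changes and the indices just before and just after
each of them. There are $O(n^{d-1})$ groups. The sum of the terms in
one group is a tensor product of at most $d-1$ entries of $A$ and at
most $d$ entries of matrices $A_t^{(l)}$, where the lengths $l\ge0$ add
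up to a number between $n-d+1$ and $n$. So its rank is $O(\nu^n)$.
Thus $o_n=O(n^{d-1}\nu^n)$, contrary to the assumption.
\end{proof}

\begin{lemma}\label{l:trace}
For every $n\ge1$ one has
$q_n\le d^2\max\{\rk P_N : n\le N<n+d^2\}$.
\end{lemma}
\begin{proof}
An entry of $A_t^{(n)}$ has the form $\sum_{|w|=n}\lambda(a_w)e_w$,
where $\lambda\colon\A\to\C$ is a matrix coefficient of a simple
$\A$-module. The kernel of the symmetric form $(y,z)\mapsto\tr_B(yz)$ on
$\A$ is an ideal. All positive powers of its elements have trace zero,
so these elements are nilpotent. Hence the ideal acts by zero on every
simple module, and $\lambda$ vanishes on it. It follows that
$\lambda(z)=\tr_B(yz)$ for some $y\in\A$.

The span of the $a_v$ with $|v|\le l$ grows strictly with $l$ until it
reaches $\A$. So $y=\sum c_va_v$, a sum over at most $d^2$ words $v$,
each of length less than $d^2$. Our entry is therefore equal to
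$$
\sum_vc_v\Bigl(\,\sum_{|w|=n}\tr(a_va_w)\,e_w\Bigr).
$$
The operator in parentheses is the coefficient of the matrix unit
$e_v$ in $P_{n+|v|}$. It is a submatrix of $P_{n+|v|}$, so its rank is
at most $\rk P_{n+|v|}$.
\end{proof}

Together, the two lemmas prove Theorem~\ref{t:product}.

\begin{remark}
One cannot always take $N=n$. If $A$ is diagonal with entries $u$ and
$-u$, then $P_n=0$ for all odd $n$.
\end{remark}

\section{Cyclic covers}\label{s:cyclic}

We now apply Theorem~\ref{t:product} to cyclic covers. In this section
$M$ is a closed connected 3-manifold, $S\subset M$ is a closed surface
(possibly empty) dual to a class $\ph$, and $F$ is a closed surface
transverse to $S$ and dual to a primitive class $\psi$. Let
$$
\pi\colon M_N\to M
$$
be the $N$-fold cyclic cover defined by $\psi$. It is glued from $N$
copies of $X(M,F)$, which we call {\em sheets}. Put $S_N=\pi^{-1}(S)$.

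Let $F'$ be a parallel copy of $F$ lying inside the first sheet. Let
$T_N\subset M_N$ be the oriented sum of $S_N$ and $F'$, that is, the
embedded surface obtained from their union by resolving the double
curves compatibly with the orientations. Thus $T_N$ coincides with
$S_N$ except in the interior of the first sheet, and its part in the
first sheet does not depend on $N$.

\begin{lemma}\label{l:mpo}
There are a matrix $A\in\End(B)\ttt\End(H)$ and a constant $C$, both
independent of $N$, such that for all $N\ge2$
$$
\rk X(M_N,S_N)=\rk P_N,\qquad \rk X(M_N,T_N)\le C\,o_{N-1}.
$$
\end{lemma}
\begin{proof}
Put $\Gamma=S\cap F$. Cutting $F$ along $\Gamma$ gives a properly
embedded surface $F^\circ$ in $X(M,S)$. Its boundary consists of a copy
of $\Gamma$ in each of the two copies of $S$. Attach a 2-handle to
$X(M,S)$ along each circle of $\del F^\circ$, and orient and frame the
cocores. The result is a cobordism $\wh X$ from $\wh S$ to $\wh S$. The
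core discs complete $F^\circ$ to a closed surface $\wh F$ in the
interior of $\wh X$, which meets each cocore once. Let $Y$ be $\wh X$
cut along $\wh F$. The boundary of $Y$ consists of two copies of
$\wh S$ and two copies of $\wh F$, and each half of a cocore joins a
marked point of $\wh S$ to a marked point of $\wh F$.

Let $H$ be the direct sum of the spaces of $\wh S$ over all colorings of
its marked points by simple objects, and let $B$ be the same sum for
$\wh F$. Summing $Z(Y)$ over all colorings of the half-cocores, we get
an operator
$$
A\colon B\ttt H\to B\ttt H.
$$

Now attach 2-handles to $X(M_N,S_N)$ in the same way, along all the
lifts of $\del F^\circ$. By \eqref{e:factor}, $\rk X(M_N,S_N)$ is the
rank of the block matrix formed by the operators of the resulting
cobordism for all colorings of the cocores. This cobordism consists of
$N$ copies of $Y$, glued cyclically along copies of $\wh F$, and each of
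its ends is a disjoint union of $N$ copies of $\wh S$. Contraction over
a copy of $B$ forces the two halves of each cocore to have the same
color, and for matching colors it performs the gluing along $\wh F$.
Therefore $P_N\in\End(H^{\ttt N})$ is our block matrix, extended by zero
to the colorings that do not match. This proves the first formula.

Since $T_N$ agrees with $S_N$ near all lifts of $F$, the same
construction applies to $X(M_N,T_N)$, with the same $\wh F$ and $B$.
The only change is that the first copy of $Y$ is replaced by another
manifold, which does not depend on $N$. It defines a matrix
$A'\in\End(B)\ttt\End(H_1)$ for some finite-dimensional space $H_1$, and
$$
\rk X(M_N,T_N)=\rk\sum_{i,j}A'_{ij}\ttt A^{(N-1)}_{ji}
\le(\dim B)^2(\dim H_1)\,o_{N-1}.\qedhere
$$
\end{proof}

\begin{theorem}\label{t:cyclic}
Suppose that $N\ph+\psi$ is fibered for all $N\ge1$. Then there is an
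integer $d\ge1$ with the following property. For every $n\ge2$ there is
an $N$ such that $n\le N<n+d^2$ and
$$
\rk X(M_N,S_N)\ge\Delta^{n\|\ph\|}/d^3.
$$
\end{theorem}
\begin{proof}
The $N$ lifts of $F$ are homologous in $M_N$. So the class $\tau$ dual to
$T_N$ satisfies
$$
N\tau=\pi^*(N\ph+\psi).
$$
Let $g_0\colon M\to\R/\Z$ be a fibration representing $N\ph+\psi$, with
fiber $\Phi_0$. The nowhere vanishing closed form
$\frac1N\pi^*dg_0$ represents the integral class $\tau$. Hence it
defines a fibration $g\colon M_N\to\R/\Z$, which we may choose so that
$Ng=g_0\circ\pi$. Let $\Phi$ be its fiber. The $N$-fold cover
$\pi^{-1}(\Phi_0)$ of $\Phi_0$ is a union of $N$ fibers of $g$. Therefore
$$
\chi_-(\Phi)=\chi_-(\Phi_0)\ge\|N\ph+\psi\|\ge N\|\ph\|-\|\psi\|.
$$
Lemmas~\ref{l:fiber} and~\ref{l:mpo} now give
$$
C\,o_{N-1}\ge\rk X(M_N,T_N)\ge\Delta^{N\|\ph\|-\|\psi\|}
\qquad(N\ge2).
$$
So Theorem~\ref{t:product} applies with $\mu=\Delta^{\|\ph\|}$ and
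$d=\dim B$. By the first formula of Lemma~\ref{l:mpo}, its conclusion is
the required inequality.
\end{proof}

\section{Virtual rank}\label{s:rank}

We can now prove the main theorem.

\begin{theorem}\label{t:main}
Let $W$ be a connected irreducible cobordism with $\del W\ne\emptyset$.
Then, for every non-trivial modular category,
$$
\vr(W)=x(W).
$$
\end{theorem}
\begin{proof}
In view of Proposition~\ref{p:upper}, only the lower bound is needed.
We first show that
\begin{equation}\label{e:sup}
\sup_{\wt W\to W}\rho(\wt W/W)\ge x(W).
\end{equation}
As noted after Definition~\ref{d:vr}, we may use disconnected covers
here. If $W$ is a ball, then $\rk W=1$ and $x(W)=0$, so \eqref{e:sup}
holds.

Assume next that $W$ is not a ball and that $\del W$ is incompressible.
Take $M=W\cup W'$ from Lemma~\ref{l:closing}, and let $\ph$ be the class
dual to $S=\del_-W$. Then $X(M,S)$ is the composition of $W$ and $W'$.
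Let $\pi\colon M'\to M$ and $\psi$ be given by Theorem~\ref{t:agol}. Put
$e=\deg\pi$ and $S'=\pi^{-1}(S)$. The composition of $\pi$ with the
retraction $M\to W$ takes $[S']$ to $e[\del_+W]$. So
Theorem~\ref{t:gabai} and Lemma~\ref{l:cut} give
$$
\|\pi^*\ph\|\ge e\,x(W).
$$
The cobordism $X(M'_N,S'_N)$ is a cover of $X(M,S)$ of degree $eN$.
Hence it is the composition of a cover $\wt W_N$ of $W$ and a cover of
$W'$, and its rank is at most $\rk\wt W_N$. By Theorem~\ref{t:cyclic},
for every $n\ge2$ there is an $N$ with $n\le N<n+d^2$ such that
$$
\rho(\wt W_N/W)\ge\frac nN\,x(W)-\frac{3\log d}{eN\log\Delta}.
$$
Letting $n\to\infty$, we get \eqref{e:sup} in this case.

In general, $W$ can be cut along finitely many disjoint discs into
pieces $W_1,\dots,W_l$, each of which is a ball or is irreducible with
non-empty incompressible boundary. Each boundary component of a piece
arises from a single component of $\del W$, so the pieces are
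cobordisms. Moreover, $W$ is obtained from their union by attaching
1-handles as in Lemma~\ref{l:handles}. A union of cuts of the $W_j$ is a
cut of $W$, so $x(W)\le\sum x(W_j)$.

Given $\varepsilon>0$, choose covers $\wt W_j\to W_j$ with
$\rho(\wt W_j/W_j)\ge x(W_j)-\varepsilon$. Replacing each of them by a
disjoint union of copies, we may assume that they have a common degree
$n$. For each 1-handle, match the $n$ lifts of one foot with the $n$
lifts of the other in any way, and attach $n$ handles accordingly. This
gives a cover $\wt W\to W$ of degree $n$. By Lemma~\ref{l:handles},
$\rk\wt W=\prod\rk\wt W_j$, so
$\rho(\wt W/W)\ge x(W)-l\varepsilon$. Thus \eqref{e:sup} holds in all
cases.

Finally, let $W_0\to W$ be a connected cover of degree $n$. Then $W_0$
is irreducible and $x(W_0)=n\,x(W)$. Applying \eqref{e:sup} to $W_0$
and dividing by $n$, we get
$\sup_{\wt W\to W_0}\rho(\wt W/W)\ge x(W)$.
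\end{proof}

In particular, the virtual rank does not depend on the category. Every
primitive class in a closed connected 3-manifold is dual to a
connected surface, so Lemma~\ref{l:powers} gives a formula for the
Thurston norm.

\begin{corollary}\label{c:norm}
Let $M$ be a closed connected irreducible 3-manifold, and let $S$ be any
connected surface dual to a primitive class $\ph$. Then
$$
\|\ph\|=\vr\bigl(X(M,S)^m\bigr)
$$
for all large $m$.
\end{corollary}

Note that closed graph manifolds are included, although they need not
virtually fiber.

\section{Permutation orbifolds}\label{s:orbifolds}

The values of $Z$ on covers can be assembled into a new field theory on
the base. This is the permutation orbifold construction; see
\cite{Ba, BS}, and \cite{SW} for orbifolds of topological field
theories in general. We recall it in the case we need. As before, $Z$
is assumed to have no anomaly.

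Fix $n,k\ge1$. For a connected surface $\Sigma$ with a base point, a
homomorphism $\beta$ from $\pi_1\Sigma$ to the symmetric group
$\mathfrak S_n$ defines an $n$-sheeted cover $\Sigma_\beta$ with a
numbered fiber over the base point. Put
$$
V_{n,k}(\Sigma)=\Bigl(\bigoplus_\beta V(\Sigma_\beta)^{\ttt k}
\Bigr)^{\mathfrak S_n},
$$
where $\mathfrak S_n$ acts by renumbering. Let $W$ be a connected
cobordism both of whose ends are non-empty and connected, with a base
point in each end. Define an operator between the two direct sums by
\begin{equation}\label{e:theta}
\Theta=\frac1{n!}\sum_{\wt W}Z(\wt W)^{\ttt k}.
\end{equation}
The sum is over the isomorphism classes of $n$-sheeted covers of $W$
with numbered fibers over both base points. The operator $\Theta$ is
unchanged by composition with renumbering on either side. So it
restricts to an operator $Z_{n,k}(W)$, of the same rank, between the
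spaces of invariants. These spaces and operators are those of a
topological field theory, the $\mathfrak S_n$-orbifold of $n$ copies of
$Z^{\ttt k}$.

Below, $\Sigma_h$ denotes the connected surface of genus $h$.

\begin{theorem}\label{t:orbifold}
Assume that $\CC$ is not pointed. Let $W$ be a connected irreducible
cobordism with non-empty connected ends, and let $x(W)=2g-2>0$. Then
there exist $n$ and $k$ such that
$$
\rk Z_{n,k}(W)>\dim V_{n,k}(\Sigma_h)\qquad\text{for all }h<g.
$$
\end{theorem}
\begin{proof}
Since $\CC$ is not pointed, $r\Delta^{2g-4}<\Delta^{2g-2}$. By
Theorem~\ref{t:main}, there is a cover $W_0\to W$, of some degree $n$,
such that
$$
\mu=\rk W_0>\nu=(r\Delta^{2g-4})^n.
$$
An $n$-sheeted cover of $\Sigma_h$ has at most $n$ components. For
$h<g$, Lemma~\ref{l:verlinde} shows that its space has dimension at most
$\nu$. Hence
\begin{equation}\label{e:orbdim}
\dim V_{n,k}(\Sigma_h)\le(n!)^{2g}\,\nu^k\qquad(h<g).
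\end{equation}

It remains to see that the other terms of \eqref{e:theta} do not cancel
the contribution of $W_0$. Number the two fibers of $W_0$, and let
$\beta_\pm$ be the resulting homomorphisms for the two ends. The block of
$n!\,\Theta$ from $\beta_-$ to $\beta_+$ has the form
$u_1^{\ttt k}+\dots+u_d^{\ttt k}$, where $u_1=Z(W_0)$ and the $u_i$ do
not depend on $k$. This is the operator $P_k$ of
Section~\ref{s:products} for the diagonal matrix with entries $u_i$.
For this matrix $o_k\ge\mu^k$. By Theorem~\ref{t:product}, there is a
constant $c>0$ such that $\rk\Theta\ge\rk P_k\ge c\mu^k$ for infinitely
many $k$. Since $\mu>\nu$, comparison with \eqref{e:orbdim} completes the
proof.
\end{proof}

\begin{corollary}\label{c:knots}
Assume that $\CC$ is not pointed. Let $K\subset S^3$ be a knot of genus
$g\ne1$, and let $X$ be the zero surgery on $K$, cut along any capped
connected Seifert surface. Then for all large $m$, the genus $g$ is the
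least $h\ge0$ such that
$$
\rk Z_{n,k}(X^m)\le\dim V_{n,k}(\Sigma_h)\qquad\text{for all }n,k.
$$
\end{corollary}
\begin{proof}
For large $m$, a capped Seifert surface of least genus lifts to a cut of
$X^m$, so the inequalities hold for $h=g$. This settles the case $g=0$.
If $g\ge2$, then by \cite{G2} the zero surgery is irreducible and the
generator of its second homology has norm $2g-2$. So
Lemma~\ref{l:powers} and Theorem~\ref{t:orbifold} exclude all $h<g$.
\end{proof}

Since $K\# K$ has genus $2g$, applying the corollary to $K\# K$ recovers
the genus of an arbitrary knot $K$.

\section{Fibered classes}\label{s:fibered}

Twisted Alexander polynomials also detect fibered classes. We finish
with an analog of this fact. It does not depend on
Sections~\ref{s:products}--\ref{s:orbifolds}: the topological part of
the proof is that of \cite{FV2}, and the rest is a divisibility theorem
of Gilmer and Masbaum.

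In this section $p\ge5$ is a prime and $Z$ is the $SO(3)$ theory at a
$p$-th root of unity \cite{BHMV}; for $p=5$ this is the Fibonacci
theory. Its values are defined up to roots of unity. The number
$D=Z(S^3)^{-1}$ is an algebraic integer and is not a unit.

\begin{theorem}[\cite{GM}]\label{t:GM}
If a closed connected 3-manifold $Y$ contains $c$ disjoint connected
closed surfaces with connected complement, then $Z(Y)/D^{c-1}$ is an
algebraic integer.
\end{theorem}

Let $S$ be a closed surface in a closed 3-manifold $Y$, and let its
dual graph have $v$ vertices and $e$ edges. In each component of the
graph, the edges outside a spanning tree give surfaces with connected
complement. Multiplying over the components of $Y$, we see that
\begin{equation}\label{e:divisible}
Z(Y)/D^{e-v}\ \text{ is an algebraic integer.}
\end{equation}

\begin{theorem}\label{t:fibered}
Let $M$ be a closed connected irreducible 3-manifold, and let
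$\ph\in H^1(M;\Z)$ be primitive. For a connected finite cover $\wt M$ of
$M$, denote by $\wt M_m$ its $m$-fold cyclic cover, possibly
disconnected, defined by the pull-back of $\ph$. Then $\ph$ is not
fibered if and only if, for some $\wt M$, all the numbers
$Z(\wt M_m)/D^m$, $m\ge1$, are algebraic integers.
\end{theorem}
\begin{proof}
Let $\ph$ be fibered. Then $Z(\wt M_m)=\tr(u^m)$ up to a root of unity,
where $u$ is the operator of the monodromy of $\wt M$. Some power of the
monodromy is a product of Dehn twists, and these act with finite order.
So $\det u$ is a root of unity. If the traces of all positive powers of
$u/D$ were algebraic integers, then so would be its eigenvalues, and
hence its determinant. This is impossible, as $D$ is not a unit.

Now let $\ph$ be not fibered. Choose an incompressible surface $S$ dual
to $\ph$ with the least number of components. We look for a cover
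$\wt M$ in which the dual graph of the preimage of $S$ has $e-v\ge1$. If
the dual graph of $S$ has first Betti number at least two, we take
$\wt M=M$. Otherwise the graph has a single cycle. Since $\ph$ is
primitive, any one edge of this cycle gives a surface dual to $\pm\ph$,
so $S$ is connected.

In the latter case put $X=X(M,S)$, so that
$\pi_1S\subset\pi_1X\subset\pi_1M$. The first inclusion is proper, since
otherwise $X$ would be a product \cite[Chapter 10]{He1}. The subgroup
$\pi_1S$ is separable in $\pi_1M$ by \cite{PW1}. Hence there is a finite
quotient $Q$ of $\pi_1M$ in which the image $Q_S$ of $\pi_1S$ is smaller
than the image $Q_X$ of $\pi_1X$. For the corresponding regular cover,
$e=[Q:Q_S]>[Q:Q_X]=v$.

In both cases, the dual graph of the preimage of $S$ in $\wt M_m$ has
$me$ edges and $mv$ vertices. It remains to apply \eqref{e:divisible}.
\end{proof}

We close with two limitations of our results. First, in
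Corollary~\ref{c:norm} the power $m$ is fixed before the covers are
chosen. We do not prove that one may instead let $m\to\infty$ in each
cover, that is, replace ranks by the dimensions of the Turaev--Viro
modules of \cite{Gi}. Second, for unitary $\CC$, Theorem~\ref{t:main}
is a formula of Ryu--Takayanagi type for the logarithm of the Schmidt
rank. Whether the same formula holds for the von Neumann entropy is
left open.

\end{document}
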